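\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\Core}{\mathrm{Core}}
\newcommand{\Tail}{\mathrm{Tail}}
\newcommand{\CVCG}{\mathrm{CVCG}}
\newcommand{\Dem}{\mathrm{Dem}}

\title{99\% Revenue in Combinatorial Auctions:\\ Tight Enhanced Competition for Subadditive Buyers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A simple auction with more buyers can earn almost as much as the optimal mechanism. Bounds on the number of buyers that do not grow with the number of items were known for additive valuations. We prove such a bound for all \emph{subadditive} valuations over independent items, and show that it is tight.

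The auction is VCG on a random sample of the buyers, with a cap on the number of winners. It uses no knowledge of the prior. For regular items, $O(n\log(1/\eps))$ i.i.d.\ buyers let it earn a $(1-\eps)$ fraction of the optimal Bayesian revenue from $n$ buyers. For $n\ge2$, every prior-independent dominant-strategy auction needs $\Omega(n\log(1/\eps))$ buyers. No such auction guarantees the full optimal revenue with any number of buyers, even when the original market has five items and two submodular buyers. If the buyers are non-identical and irregular, $O(\log(1/\eps))$ copies of each suffice for the same auction preceded by posted prices.
\end{abstract}

\section{Introduction}

Revenue-optimal mechanisms for several items are hard to use. Already for one additive buyer with independent values, they may need infinite menus of lotteries \cite{DDT17} and are intractable to compute \cite{DDT14}. Two lines of work offer a substitute.

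The first shows that simple mechanisms \emph{approximate} the optimal revenue. Its standard general model has $n$ buyers with subadditive valuations over $m$ independent items \cite{RW15}. Constant factors are known for additive buyers \cite{BILW14,Yao15}, for one subadditive buyer \cite{RW15} and for many XOS buyers \cite{CZ17}. For many subadditive buyers, \cite{DKL20} obtain a factor of $O(\log\log m)$. These guarantees allow most of the revenue to be lost.

The second follows Bulow and Klemperer \cite{BK96} and \emph{enhances competition}. For i.i.d.\ additive buyers and regular items, VCG matches the optimal revenue with $O(n\log(2+m/n))$ additional buyers if $m\ge n$, and with $O(\sqrt{nm})$ if $m\le n$. Both bounds are tight \cite{EFF17,FFR18,BW19,DRWX24}. Eden et al.\ \cite{EFF17} also treat additive valuations subject to downward-closed constraints. There the number of additional buyers is linear in $m$, which VCG cannot avoid even for unit-demand buyers.

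Feldman, Friedler and Rubinstein \cite{FFR18} proposed to aim for 99\% of the optimum and to ask for far fewer buyers in return. For one additive buyer they showed that a constant number suffices. Cai and Saxena \cite{CS21} showed that $O(n/\eps)$ additive buyers suffice for a $(1-\eps)$ fraction of the revenue from $n$, and gave a prior-independent version for regular items. Recently Huang \cite{Huang26}, answering a question from \cite{BCFLW25}, showed that for regular items a second price auction for the grand bundle with two additive buyers matches the full revenue from one.

All of these item-independent bounds assume additivity, under which competition can be examined one item at a time. In a combinatorial auction, the buyer who values an item most may have no use for it once she holds other items. Does a constant factor more competition still yield 99\% of the revenue?

\subsection{Our Contribution}

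We show that it does, throughout the subadditive model, and we determine how much competition is needed.

\medskip
\noindent\textbf{Main take away (informal):} \emph{For subadditive buyers, the revenue lost by a detail-free auction decays exponentially in the factor by which the market grows. It cannot be made to decay faster, or to vanish.}
\medskip

Our upper bounds use one auction, \emph{capped VCG}, which has an integer parameter $K$. For a market of $N$ i.i.d.\ buyers, $\CVCG_K$ is defined as follows.
\begin{enumerate}
\item Draw $y$ uniformly from $[1,K]$, and admit each buyer independently with probability $1/y$.
\item Run VCG among the admitted buyers, over the allocations in which at most $N/K$ buyers receive items.
\end{enumerate}
The auction is dominant-strategy truthful and individually rational for every outcome of its coins. When the cap is one, its second step is the second price auction for the grand bundle. For unit-demand buyers, the cap is a supply limit as in \cite{DHKN11,RTY20}.

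Let $\Rev$ be the optimal Bayesian incentive compatible revenue from the original $n$ buyers.

\begin{theorem}\label{thm:main}
There is an absolute constant $K$ with the following property. Let the buyers be i.i.d.\ and subadditive over independent regular items. For all $n$, $m$ and $\eps\in(0,1/2]$, the auction $\CVCG_K$ with $O(n\log(1/\eps))$ buyers earns at least $(1-\eps)\Rev$.
\end{theorem}

To our knowledge, no bound independent of $m$ was known even for unit-demand buyers, and no enhanced competition theorem was known for general submodular buyers. For additive buyers, the dependence on $\eps$ is exponentially better than in \cite{CS21}.

The theorem continues to hold for larger markets, and a cap of $m$ or more never binds. This gives a statement about VCG itself.

\begin{corollary}\label{cor:vcg}
In the same setting, ordinary VCG, run on a random sample from $O(m+n\log(1/\eps))$ buyers, earns at least $(1-\eps)\Rev$.
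\end{corollary}

No other prior-independent auction improves on Theorem~\ref{thm:main} by more than a constant factor in the number of buyers.

\begin{theorem}\label{thm:lb}
Let $N\ge n\ge2$. For every prior-independent, dominant-strategy truthful and individually rational auction for $N$ buyers, there are i.i.d.\ instances over independent regular items of the following kinds.
\begin{enumerate}
\item[(a)] The valuations are gross substitutes, $m=O(N/n)$, and the auction earns less than $(1-2^{-66N/n})\Rev$.
\item[(b)] The valuations are submodular, $m=5$, and the auction earns less than $\Rev$.
\end{enumerate}
\end{theorem}

By part (b), the competition complexity defined in \cite{EFF17} is \emph{infinite} for submodular buyers over independent regular items. In this model the relaxation to 99\% introduced in \cite{FFR18} is therefore necessary for a Bulow--Klemperer theorem.

Next we drop both regularity and symmetry. Without regularity the seller must use the prior, and it suffices to use it for posting prices. Without symmetry we enhance competition by duplicating buyers, as was done for single-parameter settings in \cite{HR09,FLR19}.

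\begin{theorem}\label{thm:general}
Let the buyers be independent, not necessarily identical, and subadditive over independent items with arbitrary distributions. With $O(\log(1/\eps))$ copies of each buyer, a mechanism of the following form earns at least $(1-\eps)\Rev$. Some of the buyers, in turn, may each buy one item at posted prices. The unsold items are then sold to the other buyers by $\CVCG_K$, where $K$ is an absolute constant.
\end{theorem}

\begin{theorem}\label{thm:dup}
If the items in Theorem~\ref{thm:general} are regular, then capped VCG alone earns at least $(1-\eps)\Rev$, with $K$ and the number of copies both polynomial in $1/\eps$.
\end{theorem}

Our constants are very large and have not been optimized. Like VCG, capped VCG maximizes welfare exactly, and we make no claim about its running time.

\subsection{Relation to work on approximate revenue maximization}

As noted in \cite{FFR18}, enhanced competition implies approximation. A seller who knows the prior can place each real buyer at a random position among $\lambda$ copies and simulate the others, keeping a $1/\lambda$ fraction of the revenue. Thus Theorem~\ref{thm:general} with $\eps=1/2$ contains a dominant-strategy constant-factor approximation for subadditive buyers. For the same reason, we cannot follow \cite{CS21} and amplify a known constant-factor analysis: the bound of \cite{DKL20} grows with $m$.

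Our proofs are self-contained but build on several earlier ideas. Core-tail decompositions come from \cite{LY13,BILW14}. The observation that VCG does well when welfare grows slowly with the number of buyers is from \cite{CS21}, who prove it item by item. Item prices derived from ex ante supply constraints appear in \cite{Alaei14,CZ17}. Our lower bound embeds the constructions of \cite{BCKW10,HN13} for correlated values into a market with independent items. We credit the remaining tools where we use them.

\section{Model}

There is a set $M=[m]$ of items. For a vector $c$ we write $c(S)=\sum_{j\in S}c_j$. Buyer $i\in[n]$ has a type $t=(t_j)_{j\in M}$ drawn from a product distribution $\times_jD_{ij}$, independently of the other buyers. Her value for $S\subseteq M$ is $v_i(t,S)\in[0,\infty)$, and her utility is quasi-linear.

The valuation is \emph{subadditive over independent items} \cite{RW15} if $v_i(t,\cdot)$ is monotone and subadditive, $v_i(t,\emptyset)=0$, and $v_i(t,S)$ is a measurable function of $(t_j)_{j\in S}$ alone. Let $V_{ij}=v_i(t,\{j\})$.

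A random variable $V\ge0$ is \emph{regular} if $qQ(q)$ is concave on $(0,1]$, where $Q(q)=\sup\{x:\Pr[V\ge x]\ge q\}$. The items are regular if every $V_{ij}$ is. We always assume that $\sup_xx\Pr[V_{ij}>x]<\infty$. This holds for regular items and is necessary for finite revenue. Expected values may be infinite.

The benchmark $\Rev$ is the supremum of expected revenue over all randomized, Bayesian incentive compatible, interim individually rational mechanisms for the $n$ buyers.

A \emph{copy} of buyer $i$ is an independent buyer with the same valuation function and distribution. The original buyers are partitioned into \emph{populations} of identically distributed buyers, and a copy belongs to the population of its original. With several populations, $\CVCG_K$ lets at most a $1/K$ fraction of each population receive items, where the size of a population is counted before sampling. In the i.i.d.\ case there is one population. Otherwise each original buyer may form her own. VCG always uses Clarke pivot payments.

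\section{Overview of Proofs}

To lose only an $\eps$ fraction, we first isolate the part of the revenue on which no constant factor may be lost. We fix item prices $c$ that clear, in expectation, a market a constant factor larger than the original. All values are then measured net of these prices. We split the net values into a core and a tail and show that
\[
\Rev\le(1+\eps/3)\,c(M)+\text{(a small multiple of the core and the tail)}.
\]
It remains to earn nearly all of $c(M)$ and, \emph{in addition}, a constant fraction of the core and the tail. Capped VCG does not know $c$, which appears only in its analysis.

\paragraph{Tail.} Without additivity, a mechanism can use the other items in a bundle to test a buyer's claim about her tail item, and so extract her full value for it. Such tests consume supply. Once supply is charged at $(1+\eps/3)c$, they gain only a factor of $O(\log(1/\eps))$ over posted prices.

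\paragraph{Core.} We never estimate an individual VCG payment. Averaging over the sampling rate turns the revenue into a weighted difference of the expected welfare in two markets. In the thin market we construct an allocation that collects $c(M)$ and part of the core at once. In the thick market, which is $K$ times larger, the cap limits the growth of net welfare to $O(\sqrt K)$. The thick market has relative weight $1/K$, so the thin market dominates.

\paragraph{Theorems~\ref{thm:main}, \ref{thm:general} and~\ref{thm:dup}.} For regular items the core, together with $c(M)$ in the non-identical case, bounds the tail. For other distributions, posted prices collect the tail.

\paragraph{Theorem~\ref{thm:lb}.} The tests described above can in fact be carried out, but only by a seller who knows the prior at values too rare to be observed.

\section{Preliminaries}

We use the following fact repeatedly. If $v$ is subadditive over independent items and $c\ge0$, then so is $w(t,S)=\max_{T\subseteq S}(v(t,T)-c(T))$, and $w(t,\{j\})=(v(t,\{j\})-c_j)^+$.

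\subsection{Lemmas for subadditive valuations}

\begin{lemma}[Clearing prices]\label{lem:prices}
For every $h>0$ there are prices $c\ge0$ and randomized choices $\Dem_i(t)\in\arg\max_S(v_i(t,S)-c(S))$ such that
\[
\sum_i\Pr[j\in\Dem_i(t)]\le1/h\quad\text{for all $j$, with equality if $c_j>0$.}
\]
Every $T\subseteq\Dem_i(t)$ satisfies $v_i(t,T)\ge c(T)$.
\end{lemma}

\begin{proof}
Let $u_i(t,c)=\max_S(v_i(t,S)-c(S))$. Consider the finite convex function
\[
\Psi(c)=c(M)/h+\sum_i\E[u_i(t,c)-u_i(t,0)].
\]
For $c\ge0$, buying $\{j:V_{ij}>c_j\}$ shows that $u_i(t,0)-u_i(t,c)\le\sum_j\min(V_{ij},c_j)$. The expectation of this sum is $o(\|c\|)$ as $\|c\|\to\infty$, so $\Psi$ attains its minimum over $c\ge0$. At a minimizer, some subgradient is nonnegative and vanishes on the support of $c$.

By dominated convergence of directional derivatives, the subgradients of $\Psi$ are exactly the vectors $(1/h-\sum_i\Pr[j\in\Dem_i(t)])_j$ given by randomized choices of demanded sets. This proves the first claim. If $S$ is demanded and $T\subseteq S$, then $v_i(t,T)\ge v_i(t,S)-v_i(t,S\setminus T)\ge c(T)$.
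\end{proof}

The next lemma is a Bayesian form of Feige's rounding theorem \cite{Feige09}. We prove it using the symmetry argument of \cite{FFGL13}.

\begin{lemma}[Rounding]\label{lem:round}
Let $(w_\ell,S_\ell)$ be finitely many independent pairs, each consisting of a random monotone subadditive valuation and a random set. If $\sum_\ell\Pr[j\in S_\ell]<1$ for every $j$, then the expected optimal welfare is at least $\frac12\sum_\ell\E[w_\ell(S_\ell)]$.
\end{lemma}

\begin{proof}
Make each $\ell$ the root of a tree in which every node has one child for each label other than its own. The root carries $S_\ell$. Every other node, with label $\ell'$, carries an independent copy of $S_{\ell'}$. The \emph{$j$-height} of a node is the largest number of nodes on a downward path from it whose sets all contain $j$. The expected number of such paths decays geometrically with their length, so heights are almost surely finite.

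Give $j$ to a root whose $j$-height is positive and exceeds that of every other root. Fix $\ell$. Let $X_j$ be the largest $j$-height among her children, and $X'_j$ the largest among the other roots. She receives $j\in S_\ell$ exactly when $X_j\ge X'_j$. The vectors $X$ and $X'$ are i.i.d.\ and independent of $(w_\ell,S_\ell)$. Hence the sets $\{j\in S_\ell:X_j\ge X'_j\}$ and $\{j\in S_\ell:X'_j\ge X_j\}$ have the same expected value. Their union is $S_\ell$, so subadditivity finishes the proof.
\end{proof}

The following is the stopping argument of Hoffmann-J{\o}rgensen \cite{HJ74}.

\begin{lemma}\label{lem:moment}
Let $\varphi$ be subadditive over independent items, with every single item worth at most $s$. Then $X=\varphi(t,M)$ satisfies $(\E X^2)^{1/2}\le s+\sqrt2\,\E X$.
\end{lemma}

\begin{proof}
Let $x,y\ge0$, and let $j$ be the first index with $\varphi(t,\{1,\dots,j\})>x$, if there is one. This value is at most $x+s$. So $X>x+y+s$ requires that $j$ exists and that $\varphi(t,\{j+1,\dots,m\})>y$. By independence and monotonicity, $\Pr[X>x+y+s]\le\Pr[X>x]\Pr[X>y]$. Integrating over $x$ and $y$ gives $\frac12\E[((X-s)^+)^2]\le(\E X)^2$.
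\end{proof}

\subsection{Regular distributions}

\begin{lemma}\label{lem:regular}
Let $V$ be regular and $0\le x_0\le x_1\le x$. If $\Pr[V\ge x_0]>2\Pr[V>x_1]$, then
\[
(x-x_0)\Pr[V>x]\le2(x_1-x_0)\Pr[V>x_1].
\]
\end{lemma}

\begin{proof}
The function $\phi(q)=q(Q(q)-x_0)$ is concave, and it is nonnegative at $q_0=\Pr[V\ge x_0]$. We may assume $q=\Pr[V>x]>0$. Then $\phi(q)\ge q(x-x_0)$. For $\Pr[V>x_1]<q_1\le q_0/2$ we have
\[
q_1(x_1-x_0)\ge\phi(q_1)\ge\frac{q_0-q_1}{q_0-q}\,\phi(q)\ge\frac{\phi(q)}2.
\]
Let $q_1$ decrease to $\Pr[V>x_1]$.
\end{proof}

\subsection{VCG on a random sample}

For a set $I$ of buyers, let $W(I)$ be their optimal welfare subject to the caps.

\begin{lemma}[Sampling identity]\label{lem:identity}
For each buyer $\ell$ let $Z_\ell$ be a function of her type, and suppose that $F(I)=W(I)-\sum_{\ell\in I}Z_\ell$ is integrable for every $I$. Let $f(z)$ be the expectation of $F(I)$ when each buyer is in $I$ independently with probability $z$. Then the expected revenue of $\CVCG_K$ equals
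\[
\frac{Kf(1/K)-f(1)}{K-1}.
\]
\end{lemma}

\begin{proof}
The utility of an admitted buyer $\ell$ is $W(I)-W(I\setminus\ell)$. The revenue is therefore
\[
W(I)-\sum_{\ell\in I}\big(W(I)-W(I\setminus\ell)\big)=F(I)-\sum_{\ell\in I}\big(F(I)-F(I\setminus\ell)\big).
\]
Differentiating the polynomial $f$ shows that the last sum has expectation $zf'(z)$. At $z=1/y$ the expected revenue is thus $f(1/y)-f'(1/y)/y=\frac{d}{dy}\big(yf(1/y)\big)$. Average over $y\in[1,K]$.
\end{proof}

The freedom to subtract $Z_\ell$ lets us use this identity even when the expected welfare is infinite.

\section{Core-Tail Decomposition above Clearing Prices}\label{sec:decomp}

In Sections~\ref{sec:decomp}--\ref{sec:regular} we fix $\eps\in(0,1)$, an integer $A\ge10^4$ and an even integer $k\ge2000\ln(9/\eps)$. We set $K=A^4$ and $h=128$. Capped VCG will be run with $kK$ copies of each buyer.

Take $c$ and $\Dem_i$ from Lemma~\ref{lem:prices}. Define the \emph{net} values
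\[
w_i(t,S)=\max_{T\subseteq S}\big(v_i(t,T)-c(T)\big),\qquad Y_{ij}=(V_{ij}-c_j)^+.
\]

\paragraph{Cutoff setting.}
Over $\beta\in\mathbb R_+^m$ and $\tau\in\mathbb R_+^n$, minimize the convex function
\[
\beta(M)/k+\sum_i\tau_i-\sum_{i,j}\E[\min(Y_{ij},\beta_j+\tau_i)].
\]
As in Lemma~\ref{lem:prices}, the minimum is attained. Put $T_{ij}=\beta_j+\tau_i$. The optimality conditions give numbers $q_{ij}$ with
\begin{equation}\label{eq:q}
\Pr[Y_{ij}>T_{ij}]\le q_{ij}\le\Pr[Y_{ij}\ge T_{ij}],\qquad\sum_iq_{ij}\le1/k,\qquad\sum_jq_{ij}\le1.
\end{equation}
The last two inequalities are tight when $\beta_j>0$ and when $\tau_i>0$, respectively. Consequently
\[
P:=k\sum_{i,j}q_{ij}T_{ij}=\beta(M)+k\sum_i\tau_i.
\]
By averaging, we choose $\tau_i$ and $q_{ij}$ to be equal for buyers of the same population. Now define
\[
r_{ij}=\sup_{y\ge T_{ij}}y\Pr[Y_{ij}>y],\qquad b_j=\beta_j+k\sum_ir_{ij},\qquad s_i=\tau_i+\sum_jr_{ij},\qquad\theta_{ij}=b_j+s_i.
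\]
Let $r=\sum_{i,j}r_{ij}$ and $a_{ij}=r_{ij}/\theta_{ij}$. If $\theta_{ij}=0$, then $Y_{ij}=0$ almost surely and we set $a_{ij}=0$. The \emph{tail} of a type of buyer $i$ is the set $H=\{j:Y_{ij}>A\theta_{ij}\}$. By construction,
\begin{equation}\label{eq:a}
\Pr[j\in H]\le a_{ij}/A,\qquad\sum_ia_{ij}\le1/k,\qquad\sum_ja_{ij}\le1.
\end{equation}

A \emph{core type} $t^\circ$ of buyer $i$ is a type conditioned on $H=\emptyset$. Its coordinates are independent. We couple it with an unconditioned type $t$ as follows: draw $t^\circ$ and $H$ independently, let $t$ agree with $t^\circ$ outside $H$, and draw the coordinates in $H$ from their conditional distributions.

For $R\subseteq M$, take $k/2$ copies of each buyer, with core types and net valuations. Let $\Core(R)$ be their expected optimal welfare from the items in $R$. Finally, let
\[
\Core=\Core(M),\qquad\Tail=b(M)+k\sum_is_i=P+2kr.
\]
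The goal of this section is the following bound.

\begin{lemma}[Core-tail decomposition]\label{lem:decomp}
$\displaystyle\Rev\le\Big(1+\frac\eps3\Big)c(M)+\frac{\Core}{16}+\frac{\ln(9/\eps)}k\,\Tail$.
\end{lemma}

\subsection{Tail}

Let $X_{ij}=Y_{ij}\cdot\ind[j\in H]$. For all $y>0$,
\begin{equation}\label{eq:X}
\Pr[X_{ij}>y]\le\frac{r_{ij}}{\max(y,A\theta_{ij})}.
\end{equation}

\begin{lemma}\label{lem:pair}
If $X$ and $X'$ are independent and distributed as $X_{ij}$ and $X_{i'j'}$, then
\[
\E[\min(X,X')]\le(a_{ij}r_{i'j'}+a_{i'j'}r_{ij})/A.
\]
\end{lemma}

\begin{proof}
Integrate the product of the two bounds \eqref{eq:X}. Use $xx'\le(x^2+x'^2)/2$ and $\int_0^\infty\max(y,A\theta)^{-2}dy=2/(A\theta)$.
\end{proof}

For a type $t$ of buyer $i$ with $H\ne\emptyset$, her \emph{favorite} item is the $j\in H$ with the largest $Y_{ij}$, with ties broken by index. Let $\rho_i(t)$ be her net value for all items except the favorite. If $H=\emptyset$, let $\rho_i(t)=w_i(t,M)$.

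The next lemma is the only place where the incentive constraints of the benchmark are used. Its last step compares utilities under two scalings of a menu, an idea from \cite{CTT19}.

\begin{lemma}\label{lem:profit}
In a Bayesian incentive compatible and interim individually rational mechanism, let $S(t)$ be the random bundle and $p(t)$ the interim payment of type $t$ of buyer $i$. For $\eta\in(0,1]$ and $\Lambda=1+1/\eta$,
\[
\E\big[p(t)-(1+\eta)c(S(t))\big]\le2\,\E[\rho_i(t)]+2\ln(2\Lambda)\sum_jr_{ij}.
\]
\end{lemma}

\begin{proof}
We omit the index $i$. Let $U(t)\ge0$ be the interim utility, and let $\pi(t)=p(t)-(1+\eta)\E[c(S(t))\mid t]$. Call $t$ \emph{profitable} if $\pi(t)>2\rho(t)$. Individual rationality gives $\pi(t)\le w(t,M)$, so a profitable type has a nonempty tail.

Fix $j$, and let $\mathcal T_j$ be the set of profitable types whose favorite is $j$. For $t\in\mathcal T_j$ define
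\[
x(t)=\Pr[j\in S(t)\mid t],\qquad z(t)=\E[c(S(t)\setminus j)\mid t],\qquad g(t)=x(t)Y_j(t)-U(t).
\]
By subadditivity, the expected value of $t$ for her bundle is at most $x(c_j+Y_j)+z+\rho$. Therefore
\[
p-xc_j\le g+z+\rho,\qquad\text{and so}\qquad\pi\le g+\rho-\eta z.
\]
Since $\pi>2\rho$, we get $g>\rho+\eta z\ge\eta(\rho+z)$. Hence, on $\mathcal T_j$,
\begin{equation}\label{eq:g}
g>0,\qquad\pi\le2\rho+g,\qquad p-xc_j\le\Lambda g.
\end{equation}

For $y\ge0$ let $\Phi(y)=\max\{0,\sup_{t\in\mathcal T_j}(x(t)y-g(t))\}$. Take $t'\in\mathcal T_j$ and put $y=Y_j(t')$. If $t'$ reports $t\in\mathcal T_j$, then by monotonicity and \eqref{eq:g} her utility is at least
\[
x(t)(c_j+y)-p(t)\ge x(t)y-\Lambda g(t).
\]
Thus $U(t')\ge\Lambda\Phi(y/\Lambda)$. On the other hand, $\Phi(2y)\ge2x(t')y-g(t')=2U(t')+g(t')$. Together these give
\[
g(t')\le\Gamma_j(y):=\Phi(2y)-2\Lambda\Phi(y/\Lambda).
\]

The function $\Phi$ is convex, has slopes in $[0,1]$, and vanishes at $0$. So $\Phi(y)=\int(y-u)^+d\nu(u)$ for a measure $\nu$ on $[0,\infty)$ of mass at most one, and
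\[
\Gamma_j(y)=2\int\big[(y-u/2)^+-(y-\Lambda u)^+\big]d\nu(u)\ge0.
\]
By \eqref{eq:X},
\[
\E[\Gamma_j(X_j)]=2\int\!\!\int_{u/2}^{\Lambda u}\Pr[X_j>y]\,dy\,d\nu(u)\le2r_j\ln(2\Lambda).
\]
Every type, profitable or not, satisfies $\pi(t)\le2\rho(t)+\sum_j\Gamma_j(X_j(t))$. Take expectations.
\end{proof}

\subsection{Core}

\begin{lemma}\label{lem:rho}
$\sum_i\E[\rho_i(t)]\le\Core/32+r/A$.
\end{lemma}

\begin{proof}
Under the coupling, subadditivity gives
\[
\rho_i(t)\le w_i(t^\circ,M)+\sum_{j<j'}\min(X_{ij},X_{ij'}).
\]
By Lemma~\ref{lem:pair} and \eqref{eq:a}, the minima contribute at most $r/A$ in total.

A core type is a type conditioned on an event of probability at least $1-1/A>1/2$. Hence $\sum_i\Pr[j\in\Dem_i(t^\circ)]<2/h$. Also $w_i(t^\circ,\Dem_i(t^\circ))=w_i(t^\circ,M)$. Lemma~\ref{lem:round}, applied to $h/2\le k/2$ copies of each buyer, gives $\Core\ge\frac h4\sum_i\E[w_i(t^\circ,M)]$.
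\end{proof}

\subsection{Proof of Lemma~\ref{lem:decomp}}

Sum Lemma~\ref{lem:profit} over the buyers, with $\eta=\eps/3$, so that $2\Lambda\le8/\eps$. The bundles are disjoint, so their prices add up to at most $c(M)$. By Lemma~\ref{lem:rho},
\[
\Rev\le(1+\eps/3)c(M)+\Core/16+2r\big(1/A+\ln(8/\eps)\big).
\]
Finally, $1/A\le\ln(9/8)$ and $2r\le\Tail/k$. \qed

\section{The Revenue of Capped VCG}

For $R\subseteq M$, let $\CVCG(R)$ be the expected revenue of $\CVCG_K$ when it sells the items in $R$ to $kK$ copies of each buyer. A population with $n'$ original buyers may then have $kn'$ winners. In this section we prove the following bound, which needs no regularity.

\begin{lemma}\label{lem:cvcg}
For every $R\subseteq M$,
\[
\CVCG(R)\ge\Big(1-\frac\eps3\Big)c(R)+\frac{\Core(R)}8-\frac{5\,\Tail}A.
\]
\end{lemma}

\subsubsection*{Proof outline}

We apply Lemma~\ref{lem:identity}, subtracting the amounts by which values exceed their cutoffs. For a copy $\ell$ of buyer $i$ and an item $j\in R$, let
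\[
Z_{\ell j}=(Y_{\ell j}-A\theta_{ij})^+,\qquad Z_\ell=\sum_{j\in R}Z_{\ell j}.
\]
Call $Z_{\ell j}$ the \emph{weight} of the pair $(\ell,j)$. Since $Z_{\ell j}\le X_{\ell j}$, Lemma~\ref{lem:pair} applies to the weights of any two distinct pairs.

The resulting $F(I)$ is integrable. Indeed, subadditivity gives $F(I)\le\sum_j(c_j+A\max_i\theta_{ij})$. Serving only the heaviest pair gives $F(I)\ge-\sum_{\{e,e'\}}\min(Z_e,Z_{e'})$, where the sum is over sets of two distinct pairs. It remains to bound $f(1/K)$ from below and $f(1)$ from above.

\subsection{The thin market}

We first check that core types can absorb the items at prices $c$.

\begin{lemma}\label{lem:afford}
For each $i$ there is a randomized map from core types to sets $C_i(t^\circ)$ such that $v_i(t^\circ,T)\ge c(T)$ for all $T\subseteq C_i(t^\circ)$, and $\sum_i\Pr[j\in C_i(t^\circ)]\ge1/(2h)$ whenever $c_j>0$.
\end{lemma}

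\begin{proof}
Given $t^\circ$, draw $H$ and $t$ from the coupling, and put $C_i(t^\circ)=\Dem_i(t)\setminus H$. The types $t$ and $t^\circ$ agree on this set, so Lemma~\ref{lem:prices} gives the first property. If $c_j>0$, the sum of probabilities is at least $1/h-1/(Ak)$ by \eqref{eq:a}.
\end{proof}

\begin{lemma}\label{lem:thin}
$f(1/K)\ge(1-e^{-k/(12h)})\,c(R)+\Core(R)/6-2\,\Tail/A$.
\end{lemma}

\begin{proof}
Split the copies of each buyer into $k$ blocks of size $K$. Designate half of these as \emph{core blocks} and half as \emph{clearance blocks}. Each buyer is admitted with probability $1/K$. A block is \emph{plain} if exactly one of its members is admitted and her tail is empty. Blocks are plain independently, each with probability at least $e^{-1}(1-1/A)\ge1/3$.

Give every block $\omega$ a core type $t^\circ_\omega$. If $\omega$ is plain, this is the type of its admitted member. Otherwise it is a fresh draw. These core types are independent of each other, of which blocks are plain, and of the admissions and true types in the blocks that are not plain.

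We allocate in three rounds. Round 1 uses only blocks that are not plain, and the other rounds use only plain blocks. At most one member of each block receives items, so the caps are respected.

\emph{Round 1: tail.} Order the pairs by weight, breaking ties in a fixed way. Among the pairs of positive weight that belong to its admitted members, each block nominates the heaviest, if there is one. Each nominated item goes to the buyer in its heaviest nomination. Let $J$ be the set of nominated items.

Say that two distinct pairs \emph{conflict} if they share an item or a block. An admitted pair of positive weight that is not served conflicts with a heavier admitted pair. So the welfare of this round is at least
\[
c(J)+\sum_{\ell\text{ admitted}}Z_\ell-\sum_{\substack{\{e,e'\}\text{ conflicting,}\\\text{both admitted}}}\min(Z_e,Z_{e'}).
\]
Write $a_e=a_{ij}$ and $r_e=r_{ij}$ when $e$ consists of a copy of $i$ and item $j$. Given that $e$ is admitted, the expected sum of $a_{e'}$ over admitted pairs $e'$ that conflict with $e$ is at most $3$. Indeed, by \eqref{eq:a}, the same buyer contributes at most $1$, the rest of her block at most $1$, and the other buyers of the same item at most $1$. Also $\sum_er_e\Pr[e\text{ admitted}]\le kr$. By Lemma~\ref{lem:pair}, the subtracted sum has expectation at most $3kr/A\le2\,\Tail/A$.

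\emph{Round 2: core.} Let $(S_\omega)$ be an allocation of $R$ to all the core blocks that maximizes net welfare for their core types. Write $w_\omega$ for the net valuation of $t^\circ_\omega$, so that $\E\sum_\omega w_\omega(S_\omega)=\Core(R)$. The admitted member of each plain core block receives a subset of $S_\omega\setminus J$ that attains $w_\omega(S_\omega\setminus J)$. Her value is the price of this subset plus $w_\omega(S_\omega\setminus J)$.

If $\omega$ is plain, then $J$ equals the set $J_\omega$ nominated by the other blocks. This set is independent of all core types and of whether $\omega$ is plain. We claim that $J_\omega$ can be coupled to lie inside a set that contains each item independently with probability at most $1/2$.

To see this, consider a block of copies of $i$. It nominates $j$ with some probability $p_j\le a_{ij}/A$, and $p=\sum_jp_j\le1/2$. Throw a Poisson number of balls with mean $2p$, each landing on $j$ with probability $p_j/p$. There is at least one ball with probability $1-e^{-2p}\ge p$, so the nomination, when it exists, can be coupled to be the first ball. Do this independently for all blocks. Items are then hit independently, each with probability at most $2/A$ by \eqref{eq:a}. This proves the claim.

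A uniformly random subset of $S$ has at least half the value of $S$ in expectation, for any subadditive valuation. By the claim and monotonicity,
\[
\E\sum_{\omega\text{ plain core}}w_\omega(S_\omega\setminus J)\ge\frac13\cdot\frac12\,\Core(R).
\]

\emph{Round 3: clearance.} The admitted member of each plain clearance block draws her set from Lemma~\ref{lem:afford}. Each remaining item of $R$ goes to such a buyer whose set contains it, if there is one. Every bundle assigned in this way is worth at least its price. An item with $c_j>0$ lies in none of these sets with probability at most $\exp(-\frac k2\cdot\frac13\cdot\frac1{2h})$.

Every allocated item contributes its price in exactly one round. Adding the three rounds and subtracting $\sum_{\ell\text{ admitted}}Z_\ell$ proves the lemma.
\end{proof}

\subsection{The thick market}

\begin{lemma}\label{lem:thick}
$f(1)\le c(R)+2\sqrt K\,\big(4\,\Core(R)+A\,\Tail\big)$.
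\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:prices} to the net valuations of core types on $R$, with $k$ in place of $h$. Let $d$ be the resulting prices, and let $\mu_i=\E\max_{S\subseteq R}(w_i(t^\circ,S)-d(S))$. Lemma~\ref{lem:round}, applied to the demanded sets of $k/2$ copies of each buyer, gives
\begin{equation}\label{eq:d}
d(R)+k\sum_i\mu_i\le4\,\Core(R).
\end{equation}

Consider a copy $\ell$ of buyer $i$, with coupled $t$, $t^\circ$ and $H$. Define
\[
\varphi_\ell=\max_{S\subseteq R}\big(w_i(t^\circ,S)-d(S)-Ab(S)\big),\qquad\xi_\ell=\varphi_\ell+As_i|H|.
\]
For every $S\subseteq R$,
\begin{align*}
v_i(t,S)&\le c(S)+w_i(t^\circ,S\setminus H)+\sum_{j\in S\cap H}(Ab_j+As_i+Z_{\ell j})\\
&\le c(S)+d(S)+Ab(S)+\xi_\ell+Z_\ell.
\end{align*}
Summing over the winners of the optimal capped allocation gives
\[
f(1)\le c(R)+d(R)+Ab(M)+\E\sum_{\ell\text{ wins}}\xi_\ell.
\]

The variable $\varphi_\ell$ is the value of $R$ under a valuation that is subadditive over independent items, with single items worth at most $As_i$. Its mean is at most $\mu_i$. Also $\E|H|^2\le1/A+1/A^2\le1$. So Lemma~\ref{lem:moment} gives $(\E\xi_\ell^2)^{1/2}\le2(\mu_i+As_i)$.

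A population with $n'$ original buyers has $kKn'$ members and at most $kn'$ winners, and $\mu_i$ and $s_i$ are constant on it. By the Cauchy--Schwarz and Jensen inequalities, its winners contribute at most
\[
\sqrt{kn'}\cdot\sqrt{kKn'}\cdot2(\mu_i+As_i)=2\sqrt K\,kn'(\mu_i+As_i).
\]
Sum over the populations, and use \eqref{eq:d} and the definition of $\Tail$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cvcg}}

Lemmas~\ref{lem:identity}, \ref{lem:thin} and~\ref{lem:thick}, with $K=A^4$, give
\[
\CVCG(R)\ge\big(1-2e^{-k/(12h)}\big)c(R)+\Big(\frac16-\frac8{A^2}\Big)\Core(R)-\frac{4A^3}{A^4-1}\,\Tail.
\]
Since $12h<2000$, we have $2e^{-k/(12h)}\le2\eps/9$. The other two coefficients are as claimed because $A\ge10^4$. \qed

\section{General Distributions: Posted Prices and Capped VCG}

In a \emph{posted-price stage}, $k/2$ copies of each buyer arrive in a fixed order. Each faces her own item prices, which may be infinite, and may buy at most one unsold item. Indifferent buyers buy. The \emph{premium} of the stage is the expectation of its revenue minus $c(\text{sold items})$.

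\subsection{Tail}

\begin{lemma}\label{lem:posted}
Let $y_{ij}\ge0$ and $0\le q'_{ij}\le\Pr[Y_{ij}\ge y_{ij}]$, with $\sum_iq'_{ij}\le1/k$ and $\sum_jq'_{ij}\le1$. Then some posted-price stage has premium at least $\frac k{11}\sum_{i,j}q'_{ij}y_{ij}$. The same holds for buyers with core types, if the probabilities refer to core types.
\end{lemma}

\begin{proof}
We may set $q'_{ij}=0$ whenever $y_{ij}=0$. For each copy of $i$ and each $j$ with $q'_{ij}>0$, independently post the price $c_j+y_{ij}$ with probability $q'_{ij}/(2\Pr[Y_{ij}\ge y_{ij}])$. All other prices are infinite.

Mark a buyer-item pair if the buyer's value for the item is at least her price. Pairs are marked independently, with probabilities $q'_{ij}/2$. Given that a pair is marked, with probability at least $(1-\frac12)(1-\frac14)=\frac38$ no other marked pair shares its buyer or its item. In that case the sale takes place. The premium is thus at least $\frac k2\cdot\frac12\cdot\frac38\sum q'_{ij}y_{ij}$, and some realization of the prices does at least as well.
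\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

Take $A=10^4$ and the smallest allowed $k$. By \eqref{eq:q}, Lemma~\ref{lem:posted} applies to $(q',y)=(q,T)$, for which $k\sum q'_{ij}y_{ij}=P$. It also applies to any $y_{ij}\ge T_{ij}$ with $q'_{ij}=\Pr[Y_{ij}>y_{ij}]$, for which this sum can be made arbitrarily close to $kr$. Since $\max(P,kr)\ge\Tail/3$, some posted-price stage has premium at least $\Tail/44$.

Run this stage, and then sell the unsold set $R$ by $\CVCG_K$ to $kK$ further copies of each buyer. No buyer takes part in both stages, so the mechanism is dominant-strategy truthful. The set $R$ is independent of the later buyers. By Lemma~\ref{lem:cvcg}, the total revenue is at least
\[
(1-\eps/3)c(M)+\Tail/44-\Tail/2000.
\]
If instead all posted prices are infinite, the revenue is at least
\[
(1-\eps/3)c(M)+\Core/8-\Tail/2000.
\]
The better of these two mechanisms earns at least their average, which is at least
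\[
(1-\eps/3)c(M)+\Core/16+\Tail/2000.
\]
By Lemma~\ref{lem:decomp}, this is at least $(1-\eps)\Rev$. We used $k/2+kK=O(\log(1/\eps))$ copies. \qed

\section{Regular Distributions: Capped VCG with No Prior}\label{sec:regular}

For regular items the tail is small enough that the posted prices can be omitted.

\subsection{Tail}

\begin{lemma}\label{lem:tailcore}
Suppose the items are regular. Then $\Tail\le60\,\Core+5\,c(M)$. If the buyers are i.i.d., then $\Tail\le60\,\Core$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:regular} to $V_{ij}$ with $x_1=c_j+T_{ij}$. By \eqref{eq:q}, $\Pr[V_{ij}>x_1]\le q_{ij}\le1/k$. So we may take $x_0=0$, which gives $r_{ij}\le2(c_j+T_{ij})q_{ij}$. Summing, $kr\le2P+2c(M)$.

If the buyers are i.i.d., then $q_{ij}\le1/(kn)$. Moreover $\Pr[V_{ij}\ge c_j]\ge1/(hn)$. This is trivial if $c_j=0$, and otherwise follows from Lemma~\ref{lem:prices}, since a demanded item is worth at least its price. As $k>2h$, we may take $x_0=c_j$. This gives $r_{ij}\le2T_{ij}q_{ij}$, and so $kr\le2P$.

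Thus $\Tail\le5P+4c(M)$ in general, and $\Tail\le5P$ in the i.i.d.\ case.

It remains to bound $P$. A core type has $Y_{ij}\ge T_{ij}$ with probability at least $q'_{ij}=(q_{ij}-a_{ij}/A)^+$. The premium of a posted-price stage for core types is at most its expected net welfare, and hence at most $\Core$. Since $a_{ij}T_{ij}\le r_{ij}$, Lemma~\ref{lem:posted} gives
\[
11\,\Core\ge P-kr/A\ge P-\Tail/(2A).
\]
Substitute this into the two bounds on $\Tail$ and use $5/(2A)\le1/12$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:dup}}

Let $\alpha=1$ for i.i.d.\ buyers, and $\alpha=\eps$ otherwise. Take $A=\lceil10^4/\alpha\rceil$ and any even $k\ge(2000/\alpha)\ln(9/\eps)$. Lemmas~\ref{lem:decomp} and~\ref{lem:cvcg} give
\begin{align*}
\Rev&\le(1+\eps/3)c(M)+\Core/16+\alpha\,\Tail/2000,\\
\CVCG(M)&\ge(1-\eps/3)c(M)+\Core/8-\alpha\,\Tail/2000.
\end{align*}
In both cases, Lemma~\ref{lem:tailcore} gives $\alpha\,\Tail/1000\le\Core/16+(\eps/3)c(M)$. Therefore
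\[
\CVCG(M)\ge(1-2\eps/3)c(M)+\Core/16+\alpha\,\Tail/2000\ge(1-\eps)\Rev.
\]
For i.i.d.\ buyers, $K=10^{16}$ and the smallest $k$ gives $kKn=O(n\log(1/\eps))$ buyers. Otherwise it gives $kK=O(\eps^{-5}\log(1/\eps))$ copies. For Corollary~\ref{cor:vcg}, take the smallest allowed $k$ with $kn\ge m$. \qed

\section{Matching Lower Bound}

In this section we prove Theorem~\ref{thm:lb}. Its notation is independent of the previous sections. The auction may be randomized. We need truthfulness and individual rationality for every profile of the other bids, but only in expectation over the auction's coins.

\subsubsection*{Proof outline}

One special item has an equal revenue value. The other items have a fixed value and partly substitute for the special item. The pattern of substitution reveals the scale of the special item's value, through a permutation that is part of the prior. A seller who knows the permutation collects revenue from every scale separately. A prior-independent auction sees almost none of the scales in the other bids, and earns only a constant per buyer from the special item.

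\subsection{The instances}

For $L\ge2$ and $\gamma\in(0,1]$, an \emph{$(L,\gamma)$-code} in dimension $d$ consists of probability vectors $\sigma^1,\dots,\sigma^L\in\mathbb R^d$ and vectors $x^1,\dots,x^L\in[0,1]^d$ such that
\[
\langle\sigma^a,x^a-x^b\rangle\ge\gamma\qquad\text{for all }a\ne b.
\]
Fix such a code. Put $T_s=2^sN/\gamma$ for $s\in[L]$, and $B=T_L$. The items are $0,1,\dots,d$. For $V\in[1,B]$ and a probability vector $\sigma$, define
\[
v_{V,\sigma}(S)=B\,|S\cap[d]|+\ind[0\in S]\cdot V\sum_{j\in[d]\setminus S}\sigma_j.
\]
This is a weighted coverage function, so it is monotone and submodular. Items $1,\dots,d$ are disjoint regions of measure $B$, and item $0$ covers measure $V\sigma_j$ of region $j$.

Let $\Pr[V\ge y]=1/y$ for $y\in[1,B]$. The \emph{scale} of $V$ is the largest $s$ with $T_s\le V$, or $0$ if $V<T_1$. Each scale $s\ge1$ has probability at least $1/(2T_s)$. For a permutation $\pi$ of $[L]$, the distribution $D_\pi$ draws $V$, and sets $\sigma=\sigma^{\pi(s)}$ at scale $s\ge1$ and $\sigma=\sigma^1$ at scale $0$.

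All the randomness is in the type $t_0=V$ of item $0$, and it affects only bundles that contain item $0$. So the items are independent. The single-item values are $V,B,\dots,B$, and all of them are regular.

\begin{lemma}\label{lem:opt}
For $n\ge2$ buyers drawn from $D_\pi$, we have $\Rev\ge dB+n\gamma L/8$.
\end{lemma}

\begin{proof}
Consider a menu with options $s\in[L]$. Option $s$ gives item $0$, and gives each $j\in[d]$ with probability $1-x_j^{\pi(s)}$. It costs $B$ for each item of $[d]$ received, plus a surcharge of $\gamma T_s$. Its utility for $v_{V,\sigma}$ is $V\langle\sigma,x^{\pi(s)}\rangle-\gamma T_s$.

By the code property, a buyer at scale $s\ge1$ has nonnegative utility for option $s$ and prefers it to every lower option. Her expected surcharge is therefore at least $\sum_s\gamma T_s/(2T_s)=\gamma L/2$. A purchase requires $V\ge\gamma T_1=2N$, so it has probability at most $1/(2N)$.

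Offer the menu to buyers $1,\dots,n-1$ in turn, until one of them buys. Each is reached with probability at least $1/2$. Then sell the remaining items of $[d]$ to buyer $n$ at price $B$ each. The revenue is at least $dB+(n-1)\gamma L/4$.
\end{proof}

\begin{lemma}\label{lem:pi}
For every prior-independent, dominant-strategy truthful and individually rational auction for $N$ buyers, there is a $\pi$ such that its revenue on $D_\pi$ is at most $dB+3N$.
\end{lemma}

\begin{proof}
A buyer's \emph{surcharge} is her payment minus $B$ times the number of items of $[d]$ she receives, in expectation over the auction's coins. The revenue is at most $dB$ plus the sum of the expected surcharges.

Fix the other bids and fix $\sigma$. A buyer with valuation $v_{V,\sigma}$ who reports $v_{V',\sigma}$ has utility $V\chi(V')-\psi(V')$, where $\chi(V')\in[0,1]$ and $\psi(V')$ is the surcharge. This is a truthful single-parameter mechanism on $[1,B]$. Hence $\chi$ is monotone and $\psi(V)\le V\chi(V)-\int_1^V\chi(y)\,dy$. The right side is the payment under a random posted price, and every posted price earns at most $1$. Therefore, for every event $\mathcal E$ determined by $V$,
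\begin{equation}\label{eq:one}
\E\big[\psi(V)\cdot\ind[\mathcal E]\big]\le1.
\end{equation}

Now draw $\pi$ uniformly, fix a buyer, and condition on the valuations of the others. Let $O$ be the set of positive scales they occupy. Her own $V$ keeps its distribution and is independent of $\pi$. The permutation is determined on $O$ and is uniform on the remaining scales.

By \eqref{eq:one}, scale $0$ contributes at most $1$ to her expected surcharge, and so does each scale in $O$. On all the other scales, $\sigma$ is uniform among the vectors $\sigma^a$ with $a\notin\pi(O)$, whatever the value of $V$. Averaging \eqref{eq:one} over these vectors shows that these scales contribute at most $1$ together. Since $\E|O|\le N/T_1\le1/2$, her expected surcharge is less than $3$. Some $\pi$ is no better for the auction than the average.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

If $\gamma L\ge32N/n$, then Lemmas~\ref{lem:opt} and~\ref{lem:pi} give an instance on which the auction earns at most $\frac{dB+3N}{dB+4N}\Rev$. It remains to choose the codes.

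For part (a), let $d=L=\lceil32N/n\rceil\le33N/n$, and let $\sigma^a=x^a$ be the $a$-th unit vector. Then $\gamma=1$. Each valuation is unit-demand on two items and additive on the rest, so it is gross substitutes. Here $dB=L2^LN$, so the ratio is
\[
1-\frac1{L2^L+4}<1-4^{-L}\le1-2^{-66N/n}.
\]

For part (b), let $d=4$ and take an integer $q\ge2048N/n$. Use the $L=q^3$ points $u=(1,u_2,u_3,u_4)$ with $u_2,u_3,u_4\in\{0,\frac1q,\dots,\frac{q-1}q\}$. Set $\sigma=u/\|u\|_1$ and $x=u/\|u\|_2$.

Two distinct points have Euclidean norms at most $2$ and a $2\times2$ minor of absolute value at least $1/q$. By Lagrange's identity, the angle $\vartheta$ between them has $\sin\vartheta\ge1/(4q)$. Hence
\[
\langle\sigma,x-x'\rangle=\frac{\|u\|_2}{\|u\|_1}(1-\cos\vartheta)\ge\frac{\sin^2\vartheta}4\ge\frac1{64q^2}=:\gamma.
\]
So $\gamma L=q/64\ge32N/n$, with five items in total. \qed

\paragraph{Tightness of the other theorems.}
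The logarithm in Theorem~\ref{thm:general} is necessary for mechanisms of that form, although they know the prior. On $D_\pi$, posted prices earn at most $1$ per buyer from item $0$. The revenue of VCG is at most the optimal welfare without any one buyer. It is thus at most $B$ for each remaining item of $[d]$ plus the second highest $V$, whose mean is at most the number of participants. The total is at most $dB+N$, so the calculation of part (a) applies.

The polynomial dependence in Theorem~\ref{thm:dup} is necessary for capped VCG, even with one item. Suppose there are $\lambda$ copies, and put $q=\lambda^{-2}$. Let one buyer have value $1$, and let another have $\Pr[V>y]=q/y$ for $y\ge q$. Offering the second buyer a very high price and otherwise selling to the first shows that $\Rev\ge1+q$. The expected second highest value among all copies is at most $1+\int_1^\infty\binom\lambda2(q/y)^2dy\le1+q/2$. So a $(1-\eps)$ guarantee requires $\lambda\ge1/(2\sqrt\eps)$.

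\end{document}
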